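\documentclass{article}
\usepackage{amsmath,amssymb}

\def\E{\mathop{\hbox{\sf E}}\nolimits}
\def\P{\mathop{\hbox{\sf P}}\nolimits}
\def\R{{\bf R}}
\def\ee{{\bf e}}
\def\osc{\mathop{\rm osc}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}

\title{The Number of Pareto Optima of Random Linear Objectives.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract}
Moitra and O'Donnell proved that a $0$--$1$ problem with $n$ variables, $d$ randomly perturbed linear objectives and one arbitrary objective has $O(n^{2d})$ Pareto optima on average. For $d\geq2$ the known lower bounds have exponent at most $d$. We show that the true exponent is $2d$. More precisely, for $d+1$ random linear objectives on $\{0,1\}^n$, the number of Pareto optima divided by $(n^2/\ln n)^d$ converges in $L^1$ to an explicit constant. For the uniform random knapsack problem this constant is $\pi^2/9$. The proof shows that, near the Pareto front, the objective values have the local statistics of a random energy model.

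\section{Introduction and results}

Suppose that several objectives are to be maximized at once over a set of $0$--$1$ vectors. A solution is called Pareto optimal if no other solution is at least as good in every objective and better in one. Many algorithms, starting with that of Nemhauser and Ullmann for the knapsack problem \cite{NU}, list all such solutions, and their running time is governed by the length of the list. In the worst case the list is exponentially long. Beier and V\"ocking \cite{BV1} discovered that a little randomness in the coefficients makes it polynomial.

The standard setting for this phenomenon is the following smoothed model. An adversary chooses a set of solutions in $\{0,1\}^n$ and one arbitrary objective. There are $d$ further objectives, which are linear. Their $dn$ coefficients are independent, and the adversary chooses for each of them a density on $[-1,1]$ bounded by $\phi$. Let ${\cal P}_d(n,\phi)$ be the supremum, over all these choices, of the expected number of Pareto optima.

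For $d=1$ this quantity is of order $n^2$ when $\phi$ is fixed \cite{BV1,BRRV}. The lower bound in \cite{BV1} uses an adversarial objective with exponentially growing coefficients. For general $d$, R\"oglin and Teng \cite{RT} found the first polynomial upper bound. Moitra and O'Donnell \cite{MO} then proved
\begin{equation}\label{mo}
{\cal P}_d(n,\phi)\leq C_d\,\phi^{d(d+1)/2}\,n^{2d},
\end{equation}
and Brunsch and R\"oglin \cite{BR} obtained $C_d\,\phi^dn^{2d}$ for quasiconcave densities. In the other direction, Brunsch, Goyal, Rademacher and R\"oglin \cite{BGRR} proved a lower bound of order $n^d$ when all $d+1$ objectives are random, by counting cells of hyperplane arrangements. They also proved a smoothed lower bound of order $n^{d-3/2}\phi^d$, for $\phi$ not too large. To our knowledge these are the best bounds available; see \cite{R} for a survey.

This leaves two problems. (i) Where between $d$ and $2d$ does the exponent of $n$ lie, for $d\geq2$? (ii) How many Pareto optima does the simplest instance have, in which all of $\{0,1\}^n$ is allowed and all objectives are random? The results above do not give the order of magnitude in (ii) even for $d=1$.

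We solve both problems with an idea from the theory of disordered systems. The local REM conjecture of Bauke and Mertens \cite{BaMe} says that correlated random energies look like a Poisson process on the scale of their spacing. It was proved for number partitioning in \cite{BCP,BK1}, for many spin systems in \cite{BK2}, and for directed polymers by Kurkova \cite{K}. A recent result of this type for randomly sampled levels of a linear Hamiltonian is \cite{CF}. We use the argument of \cite{K}, where the tuples of configurations in a factorial moment are sorted by the rank of a $0$--$1$ incidence matrix. Typical tuples obey a local limit theorem. A tuple of deficient rank has an atypical basis, and this basis has only boundedly many completions.

Let us see what Poisson statistics predict. Put $D=d+1$ and $\ee=D^{-1/2}(1,\ldots,1)$. Consider a Poisson process in $\R^D$ with intensity $We^{-b\cdot y}dy$, where $W>0$ and $b\cdot\ee>0$. If all $b_i>0$, the orthant above $y$ has mass $u(y)=We^{-b\cdot y}/\prod b_i$, so the maximal points have intensity $ue^{-u}\prod b_i$. If some $b_i\leq0$, there are no maximal points. Integrating along the lines parallel to $\ee$, we find that a cylinder with axis $\ee$ and cross-section of volume one contains on average
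\begin{equation}\label{pois}
\frac{b_1^+\cdots b_D^+}{b\cdot\ee}
\end{equation}
maximal points. This does not depend on $W$. The task is therefore to find the local slope $b$ at each place of the Pareto front.

We now define the model. Let $v_1,\ldots,v_n$ be independent random vectors in $\R^D$ with a common density $f$, and put
$$V(x)=\sum_{j=1}^nx_jv_j,\qquad x\in\{0,1\}^n.$$
The coordinates of $V(x)$ are the objectives. Let $X_n$ be the number of $x$ for which there is no $x'\neq x$ with $V(x')\geq V(x)$ coordinatewise. Write $\osc_\delta f(v)=\sup_{|u-v|<\delta}|f(u)-f(v)|$. We assume that for some $C,c>0$
\begin{equation}\label{ass}
f(v)\leq Ce^{-c|v|},\qquad \int\osc_\delta f(v)\,dv\leq C\delta\quad(0<\delta\leq1).
\end{equation}
Every log-concave density satisfies (\ref{ass}).

Let $\theta$ be the unit vector orthogonal to $v_1,\ldots,v_d$ with $\theta\cdot\ee>0$. Let $\vol(v_1,\ldots,v_d)$ be the $d$-dimensional volume of the parallelepiped that these vectors span. Put
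$$\rho(\theta)=\int_{\theta^\perp}f(w)\,dw,\qquad \kappa=\frac{\pi^2\rho(\theta)}{3d}.$$
Our first theorem answers (ii).

\begin{theo}\label{th1}
Let $d\geq1$ and let $f$ satisfy (\ref{ass}). Then, as $n\to\infty$,
$$\Big(\frac{\ln n}{n^2}\Big)^dX_n\ \longrightarrow\ \gamma(f):=\frac1{d!}\,\E\big[\vol(v_1,\ldots,v_d)\,\kappa^d\,\theta_1^+\cdots\theta_D^+\big]$$
in $L^1$, and hence in probability.
\end{theo}

For standard Gaussian coefficients, $\gamma(f)=\frac1{d!}\big(\frac{\pi}{12d}\big)^d$. For the knapsack problem with independent profits and weights uniform on $[0,1]$, we get
$$X_n\sim\frac{\pi^2}{9}\,\frac{n^2}{\ln n}.$$
These constants are computed in the Appendix. The second theorem answers (i).

\begin{theo}\label{th2}
Let $d\geq1$. For every $\phi\geq1/2$,
$$\lim_{n\to\infty}\frac{\ln{\cal P}_d(n,\phi)}{\ln n}=2d.$$
Moreover, there is $c_d>0$ such that for every $\phi\geq2$ and all $n\geq n_0(d,\phi)$,
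$${\cal P}_d(n,\phi)\geq c_d\,\frac{\phi^d\,n^{2d}}{(\ln n)^d}.$$
This lower bound holds with solution set $\{0,1\}^n$, a linear adversarial objective, and coefficients uniform on intervals.
\end{theo}

The lower bound matches the upper bound of \cite{BR} up to the factor $(\ln n)^d$. By Theorem \ref{th1}, this factor is really present for identically distributed vectors. We do not know whether an adversary can remove it when $d\geq2$.

Both theorems rest on a local REM statement. The convex hull of the points $V(x)$ is the zonotope ${\cal Z}=\sum_j[0,1]v_j$. Its facet with outer normal $\theta$ consists of the points
\begin{equation}\label{z}
z=\sum_{j\leq d}\alpha_jv_j+\sum_{j>d:\ \theta\cdot v_j>0}v_j,\qquad\alpha\in[0,1]^d.
\end{equation}
Throughout the paper we write
$$L=\ln n,\qquad r=L/n.$$

\begin{theo}\label{th3}
Assume (\ref{ass}). For almost every $(v_1,\ldots,v_d)$ and every $\alpha\in(0,1)^d$, the following holds conditionally on $v_1,\ldots,v_d$. There are random numbers $m_n$, with $m_n/L\to d/(2\kappa)$ in probability, such that the point process $\Xi_n$ formed by the points
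$$\frac{V(x)-z}{r}+\frac{m_n}{\theta\cdot\ee}\,\ee,\qquad x\in\{0,1\}^n,$$
converges in law, for the vague topology, to a mixed Poisson process $\Xi$ with intensity $We^{-\kappa\theta\cdot y}dy$. The random variable $W$ is positive and bounded. Moreover, for every $C_0>0$,
\begin{equation}\label{tail}
\lim_{a\to\infty}\limsup_{n\to\infty}\P\big(\exists y\in\Xi_n:\ \theta\cdot y\geq a,\ |y|\leq C_0\,\theta\cdot y\big)=0.
\end{equation}
\end{theo}

The front thus lies at depth $rm_n\sim 3d^2L^2/(2\pi^2\rho(\theta)n)$ below the facet. The order $L^2/n$ is familiar from the work of Lueker \cite{L} and of Dyer and Frieze \cite{DF} on integrality gaps.

\section{Proofs of the theorems.}

We use the method of moments in the following form. For constant $W$, this is the kind of criterion used in \cite{BK1,K}. Boxes are taken with respect to a fixed orthonormal basis.

\begin{theo}\label{tc}
Let $\Xi_n$ be point processes on $\R^D$, let $\nu$ be a measure with a locally bounded density, and let $W\geq0$ be a bounded random variable. Suppose that for every $l$ and all bounded boxes $\Lambda_1,\ldots,\Lambda_l$, the expected number of $l$-tuples of different points of $\Xi_n$ in $\Lambda_1\times\cdots\times\Lambda_l$ tends to $\E[W^l]\prod_i\nu(\Lambda_i)$. Then $\Xi_n$ converges in law to the mixed Poisson process with intensity $W\nu$.
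\end{theo}

Indeed, the joint factorial moments of the counts in disjoint boxes converge to those of a law with finite exponential moments, and such a law is determined by its moments.

The next lemma is the rank argument of \cite{K}, written for subsets in place of paths. Here and below, $w_S$ means $\sum_{j\in S}w_j$, and similarly for other letters.

\begin{lem}\label{rank}
Let $S_1,\ldots,S_q$ be finite sets with linearly independent indicator vectors.

(a) If the $w_j$ are independent vectors in $\R^d$ with densities bounded by $K$, then $(w_{S_1},\ldots,w_{S_q})$ has a density bounded by $K^q$.

(b) The span of the indicator vectors contains at most $2^q$ vectors with entries in $\{0,1\}$.

(c) Suppose that every non-empty subset of $\{1,\ldots,q\}$ equals $\{i:j\in S_i\}$ for some $j$. Then $S_1,\ldots,S_q$ are the only non-empty sets whose indicator vectors lie in the span.
\end{lem}

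\noindent{\it Proof.} Choose $q$ indices $j$ on which the indicator vectors form an invertible matrix. Its determinant is a non-zero integer. Conditioning on all other $w_j$ gives (a). A vector of the span is determined by its entries at these $q$ indices, which gives (b). In (c), the one-element subsets force every coefficient of the linear combination to be $0$ or $1$. The two-element subsets then forbid two coefficients equal to $1$. \hfill$\Box$

\medskip

We also use the classical local limit theorem \cite[\S19]{BhR}. If the $w_j$ are i.i.d.\ centred vectors in $\R^d$ with a bounded density and finite variance, then the density of $k^{-1/2}(w_1+\cdots+w_k)$ converges uniformly to the Gaussian density with the same covariance. In particular, the density of $w_1+\cdots+w_k$ is at most $Ck^{-d/2}$.

\bigskip

\noindent{\bf Informal proof of Theorem \ref{th1}.}
The zonotope has of order $n^d$ facets, each of size of order one. Starting from a facet with normal $\theta$, a change of the variable $x_j$ moves us inwards by $|\theta\cdot v_j|$. The smallest of these costs have spacing of order $1/n$. As for partitions of an integer into distinct parts, the number of sets of changes with total cost at most $s$ is about $\exp\sqrt{2\pi^2\rho(\theta)ns/3}$.

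Along the facet, the corresponding points are spread over a region of polylogarithmic size. They begin to dominate each other when their spacing is about $1/n$, that is, when there are about $n^d$ of them. At this depth the logarithm of their number has slope $\kappa n/L$. Only about $L$ variables are active there, so the spacing is exponentially small in the number of active variables. This is the regime of the local REM conjecture, and we expect a Poisson process with $b=\kappa\theta n/L$. By (\ref{pois}), a facet with $\theta>0$ carries of order $(n/L)^d$ Pareto optima. Summing over the facets gives the constant $\gamma(f)$.

One must still show that the rare places where this picture fails do not carry a noticeable part of the Pareto optima. We do so by proving that most Pareto optima are well separated from each other.

We now give the rigorous proofs, first of Theorem \ref{th3}, then of Theorems \ref{th1} and \ref{th2}.

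\bigskip

\noindent{\bf Preliminaries.}
Replacing $v_j$ by $-v_j$ (and $\alpha_j$ by $1-\alpha_j$ if $j\leq d$) translates the set $\{V(x)\}$ and the point $z$ by the same vector. Replacing $f(v)$ by $(f(v)+f(-v))/2$ preserves (\ref{ass}), $\rho$ and $\gamma(f)$. So in the proofs of Theorems \ref{th1} and \ref{th3} we assume that $f$ is even.

Two consequences of (\ref{ass}) are checked in the Appendix. First,
\begin{equation}\label{ball}
\P\Big(\inf_{|u-v_1|<\delta}f(u)<\delta\Big)\leq C\sqrt\delta\qquad(0<\delta\leq1).
\end{equation}
Since $v_1\in\theta^\perp$, this gives $\rho(\theta)>0$ almost surely. Second, almost surely,
\begin{equation}\label{slice}
\int_{\theta^\perp}\osc_\delta f(w)\,dw=O(\delta^{1/4})\qquad(\delta\to0).
\end{equation}

For $j>d$ write
$$-{\rm sign}(\theta\cdot v_j)\,v_j=w_j-s_j\theta,\qquad s_j\geq0,\quad w_j\in\theta^\perp.$$
Given $v_1,\ldots,v_d$, the pairs $(s_j,w_j)$ are i.i.d.\ with density $2f(w-s\theta)$. We encode $x$ by the set $S$ of indices $j>d$ with $x_j\neq{\bf 1}\{\theta\cdot v_j>0\}$, together with the set $B=\{j\leq d:x_j=1\}$. Then
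\begin{equation}\label{code}
V(x)-z=w_S-\tau_B-s_S\theta,\qquad \tau_B=\sum_{j\leq d}\big(\alpha_j-{\bf 1}\{j\in B\}\big)v_j.
\end{equation}
For $\alpha\in(0,1)^d$, the $2^d$ vectors $\tau_B\in\theta^\perp$ are distinct and non-zero.

\bigskip

\noindent{\bf Proof of Theorem \ref{th3}.}
Fix $\alpha$ and $v_1,\ldots,v_d$ such that $\rho=\rho(\theta)>0$ and (\ref{slice}) holds. In this proof, constants may depend on them and on the boxes considered.

\medskip

\noindent{\it Step 1. The active variables.}
Put $t_j=s_j/r$. We shall have $m_n=O(L)$ with probability tending to one. So only the indices with $t_j\leq L^2$ affect the points of $\Xi_n$ in a given half-space $\{\theta\cdot y\geq-a\}$. We discard all other indices $j>d$.

Each index is kept with probability $O(L^3/n)$. Hence, up to $o(1)$ in total variation, the remaining pairs $(t_j,w_j)$ form a Poisson process on $[0,L^2]\times\theta^\perp$ with intensity $2(n-d)rf(w-rt\theta)$. By (\ref{slice}), this intensity differs from $2Lf(w)$ by $o(1)$ in the $L^1$ norm. We may therefore assume the following: the $t_j$ form a Poisson process of intensity $2\rho L$ on $[0,L^2]$, and the $w_j$ are i.i.d.\ with density $f/\rho$ on $\theta^\perp$, independently of the $t_j$. This density is even and bounded, and has a finite non-degenerate covariance matrix $\Gamma$.

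By Chebyshev's inequality, the measures $L^{-1}\sum_je^{-\kappa t_j/4}\delta_{t_j}$ converge weakly, in probability, to $2\rho e^{-\kappa t/4}dt$. By Skorokhod's representation we may assume almost sure convergence, and we now condition on the $t_j$. Then
\begin{equation}\label{lln}
\frac1L\sum_jg_n(t_j)\to2\rho\int_0^\infty g(t)\,dt
\end{equation}
whenever the $g_n$ are continuous, $|g_n(t)|\leq Ce^{-\kappa t/4}$, and $g_n\to g$ locally uniformly. The limits and constants below do not depend on the $t_j$, so the conditioning can be removed at the end by bounded convergence.

\medskip

\noindent{\it Step 2. Counting sets at a given depth.}
For $k>0$, let $\mu$ be the law of the random set $S$ that contains each $j$ independently with probability $p_j=(1+e^{kt_j})^{-1}$. Put
$$m=\sum_jp_jt_j,\qquad H=km+\sum_j\ln(1+e^{-kt_j}).$$
Then for every set $S$,
\begin{equation}\label{tilt}
1=e^H\,e^{-k(m-t_S)}\,\mu(S).
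\end{equation}
The function $H(k)$ is continuous and strictly decreasing. We have
$$\int_0^\infty\ln(1+e^{-t})\,dt=\int_0^\infty\frac{t\,dt}{1+e^t}=\frac{\pi^2}{12},$$
so (\ref{lln}) gives $H(k)/L\to d\kappa/k$ for every $k\geq\kappa/2$. For large $n$ there is thus a unique $k=k_n$ with
\begin{equation}\label{H}
e^H=r^{-d}L^{(d+1)/2},
\end{equation}
and $k_n\to\kappa$. We fix this $k$ and let $m_n=m$. (If (\ref{H}) has no solution, we put $m_n=0$.) By (\ref{lln}),
$$m/L\to\frac{\pi^2\rho}{6\kappa^2}=\frac d{2\kappa},\qquad\frac1L\sum_jp_j(1-p_j)t_j^2\to\sigma^2>0.$$
We show in the Appendix that, for every bounded interval $I$,
\begin{equation}\label{llt}
\sqrt L\,\mu(m-t_S\in I)\to\frac{|I|}{\sigma\sqrt{2\pi}},\qquad\sup_u\mu\big(t_S\in[u,u+1]\big)\leq\frac C{\sqrt L}.
\end{equation}

Write $\ee/(\theta\cdot\ee)=\theta+\ee'$ with $\ee'\in\theta^\perp$. By (\ref{code}), the point of $\Xi_n$ with code $(S,B)$ is
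$$(m-t_S)\,\theta+\frac{w_S-\tau_B+rm\ee'}r.$$
Take bounded boxes $\Lambda_i=\{u\theta+w:u\in I_i,\ w\in J_i\}$, $i=1,\ldots,l$, with $J_i\subset\theta^\perp$. Two points with the same $S$ and different $B$ are at distance at least $c/r$. So for large $n$ the moment in Theorem \ref{tc} equals
\begin{equation}\label{sum}
\sum_{B_1,\ldots,B_l}\ \sum_{\substack{S_1,\ldots,S_l\ {\rm different}\\ m-t_{S_i}\in I_i}}\P\big(\forall i:\ w_{S_i}\in\tau_{B_i}-rm\ee'+rJ_i\big).
\end{equation}
All sets in this sum are non-empty, since $m\to\infty$.

\medskip

\noindent{\it Step 3. Regular tuples.}
For a non-empty $F\subset\{1,\ldots,l\}$, let $n_F$ be the number of $j$ with $\{i:j\in S_i\}=F$. Under $\mu^{\otimes l}$ it is a sum of independent indicators. Its mean is $(c_F+o(1))L$, where
$$c_F=2\rho\int_0^\infty p^{|F|}(1-p)^{l-|F|}\,dt>0,\qquad p=p(t)=(1+e^{\kappa t})^{-1}.$$
Call the tuple {\it regular} if every $n_F$ is within $L^{2/3}$ of its mean. By Chernoff's bound,
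\begin{equation}\label{irr}
\mu^{\otimes l}(\hbox{the tuple is not regular})\leq Ce^{-cL^{1/3}}.
\end{equation}
For large $n$, the sets of a regular tuple are different. By (\ref{tilt}), (\ref{llt}) and (\ref{irr}), the number of regular tuples in the inner sum of (\ref{sum}) is
\begin{equation}\label{count}
(1+o(1))\prod_{i=1}^l\frac{e^H}{\sigma\sqrt{2\pi L}}\int_{I_i}e^{-\kappa u}\,du.
\end{equation}

Consider any sequence of regular tuples. Let $Y_F$ be $L^{-1/2}$ times the sum of the $w_j$ counted by $n_F$. These vectors are independent, and the density of $Y_F$ converges uniformly to the centred Gaussian density with covariance $c_F\Gamma$. We have
$$L^{-1/2}w_{S_i}=Y_{\{i\}}+R_i,\qquad R_i=\sum_{F\ni i,\ |F|\geq2}Y_F.$$
The joint density of these $l$ vectors at $(y_1,\ldots,y_l)$ is $\E\prod_ig_i(y_i-R_i)$, where $g_i$ is the density of $Y_{\{i\}}$. The $g_i$ converge uniformly and $(R_i)$ converges in law. Hence, at points tending to $0$, the joint density tends to the density at $0$ of the limiting Gaussian vector.

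That Gaussian vector has the law of $(G_0+G_1,\ldots,G_0+G_l)$ with independent centred Gaussian $G_i$. Here $G_0$ has covariance $(2\rho\int p^2)\Gamma$, and the others have covariance $(2\rho\int p(1-p))\Gamma$. If $g$ is the density of $G_1$, the density at $0$ equals $\E[g(G_0)^l]$. Since $\tau_B-rm\ee'$ is bounded, the probability in (\ref{sum}) is
$$(1+o(1))\,\E[g(G_0)^l]\,\prod_{i=1}^lr^dL^{-d/2}|J_i|,$$
uniformly over regular tuples. By (\ref{H}) and (\ref{count}), their contribution to (\ref{sum}) tends to
$$\E[W^l]\prod_{i=1}^l\int_{\Lambda_i}e^{-\kappa\theta\cdot y}\,dy,\qquad W=\frac{2^dg(G_0)}{\sigma\sqrt{2\pi}}.$$

\medskip

\noindent{\it Step 4. The other tuples.}
Consider a tuple in (\ref{sum}) which is not regular, and let $q\geq1$ be the rank of its indicator vectors. Up to a permutation, $S_1,\ldots,S_q$ form a basis.

The $q$-tuple $(S_1,\ldots,S_q)$ is not regular. This is clear if $q=l$. If $q<l$, regularity and Lemma \ref{rank}(c) would force $S_{q+1}$ to equal one of $S_1,\ldots,S_q$, which is excluded.

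By (\ref{tilt}) and (\ref{irr}), there are at most $Ce^{qH}e^{-cL^{1/3}}$ such bases. By Lemma \ref{rank}(b), each has at most $2^{q(l-q)}$ completions. By Lemma \ref{rank}(a), each probability is at most $Cr^{dq}$. In view of (\ref{H}), these tuples contribute at most
$$C\sum_{q=1}^lL^{q(d+1)/2}e^{-cL^{1/3}}\to0.$$
Theorem \ref{tc} now gives the convergence of $\Xi_n$.

\medskip

\noindent{\it Step 5. Proof of (\ref{tail}).}
The points with $S=\emptyset$ have $\theta\cdot y=m=O(L)$ and $|y|\geq c/r$. For large $n$ they are outside the region in (\ref{tail}).

Take a unit box on which $\theta\cdot y\in[u,u+1]$, with $u\geq0$. For non-empty $S$, the density of $w_S$ is at most $C$, and at most $CL^{-d/2}$ if $S$ is regular. By (\ref{tilt}), (\ref{llt}) and (\ref{irr}), the expected number of points with $S\neq\emptyset$ in the box is at most
$$Ce^He^{-ku}r^d\big(L^{-(d+1)/2}+e^{-cL^{1/3}}\big)\leq Ce^{-\kappa u/2}.$$
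The part of the region with $\theta\cdot y\in[u,u+1]$ is covered by $C(1+u)^d$ such boxes. Summing over $u=a,a+1,\ldots$ proves (\ref{tail}). \hfill$\Box$

\bigskip

\noindent{\bf Proof of Theorem \ref{th1}.}
Let $\Pi$ be the orthogonal projection on $\ee^\perp$, and let $\omega_d$ be the volume of the unit ball of $\R^d$. We call $V(x)$ a Pareto point if $x$ is Pareto optimal.

\medskip

\noindent{\it Step 1. Averaging over the facets.}
For $y\in\ee^\perp$, let $N(y)$ be the number of Pareto points $p$ with $|\Pi p-y|<r$. Then
\begin{equation}\label{fub}
\omega_dr^dX_n=\int_{\ee^\perp}N(y)\,dy.
\end{equation}
Almost surely, the facets of ${\cal Z}$ whose outer normal has positive scalar product with $\ee$ correspond bijectively to the $d$-element subsets of $\{1,\ldots,n\}$. The facet of $\{1,\ldots,d\}$ is given by (\ref{z}). The projections of these facets tile $\Pi{\cal Z}$, and the projection of (\ref{z}) has volume
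$$\Delta=(\theta\cdot\ee)\vol(v_1,\ldots,v_d).$$
All moments of $\Delta$ are finite. From now on, $\alpha$ is uniform on $[0,1]^d$ and independent of the $v_j$. We write $N=N(\Pi z)$. By exchangeability,
\begin{equation}\label{facet}
\E\int_{\Pi{\cal Z}}N(y)\,dy=\binom nd\E[\Delta N].
\end{equation}
The same formula holds for any other non-negative function of $y$ and of the unordered family $\{v_j\}$.

\medskip

\noindent{\it Step 2. The limit law of $N$.}
Condition on $v_1,\ldots,v_d$ and $\alpha$. Then $N$ is the number of maximal points of $\Xi_n$ in the cylinder ${\cal C}=\{|\Pi y|<1\}$. Let $N^{(a)}$ be the same count for the restriction of $\Xi_n$ to the ball $\{|y|<a\}$. We claim that
\begin{equation}\label{trunc}
\lim_{a\to\infty}\limsup_{n\to\infty}\P(N\neq N^{(a)})=0.
\end{equation}
Each assertion in the following argument holds with probability as close to one as we wish, for large $n$.

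Since $W>0$, the process $\Xi_n$ has a point in a large fixed ball. This point dominates all points of ${\cal C}$ with $\ee\cdot y\leq-a'$, if $a'$ is large. By (\ref{tail}), after increasing $a'$, there is no point in ${\cal C}$ with $\ee\cdot y\geq a'$. So, for large $a$, only the points in the bounded set ${\cal C}'={\cal C}\cap\{|\ee\cdot y|<a'\}$ can be counted by $N$ or $N^{(a)}$.

Suppose first that all $\theta_i>0$. If $a$ is large, any $y$ with $|y|\geq a$ that dominates a point of ${\cal C}'$ satisfies $|y|\leq C_0\,\theta\cdot y$, where $C_0$ depends only on $\theta$. By (\ref{tail}) there is no such point, and $N=N^{(a)}$.

Suppose next that some $\theta_i<0$. Then every translate of the positive orthant has infinite intensity, so $\Xi$ almost surely has a point strictly dominating the closure of ${\cal C}'$. For large $a$, the process $\Xi_n$ therefore has such a point in $\{|y|<a\}$, and $N=N^{(a)}=0$. Almost surely no $\theta_i$ vanishes, so (\ref{trunc}) is proved.

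The same argument applies to $\Xi$. Also, $N^{(a)}$ is a function of the point configuration which is almost surely continuous at $\Xi$. Hence $N$ converges in law to the number $N_\infty$ of maximal points of $\Xi$ in ${\cal C}$. Formula (\ref{pois}) with $b=\kappa\theta$ gives, after averaging over $v_1,\ldots,v_d$,
\begin{equation}\label{mean}
\E[\Delta N_\infty]=\omega_d\,d!\,\gamma(f).
\end{equation}

\medskip

\noindent{\it Step 3. The lower bound.}
For $A>0$ put
$$I_A=n^{-d}\int_{\Pi{\cal Z}}\min(N(y),A)\,dy.$$
By Steps 1 and 2, $\E I_A\to c_A:=\E[\Delta\min(N_\infty,A)]/d!$.

The square $I_A^2$ is a sum over pairs of facets. The pairs whose index sets intersect contribute $O(1/n)$ to its mean. For two disjoint index sets, condition on their $2d$ vectors and on the two parameters $\alpha,\alpha'$. Almost surely the two normals $\theta,\theta'$ are not parallel, and neither is orthogonal to a vector of the other set.

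The proof of Theorem \ref{th3} and Step 2 use only the vectors in the slab $|\theta\cdot v|\leq L^3/n$ for the first facet, and those in the slab $|\theta'\cdot v|\leq L^3/n$ for the second. For large $n$, neither slab contains a conditioned vector of the other facet. Those of the remaining $n-2d$ vectors which fall in the union of the slabs form a Poisson process, up to $o(1)$ in total variation. The expected number in the intersection of the slabs is $O(L^6/n)$. So the contents of the two slabs are independent, up to $o(1)$ in total variation. By (\ref{trunc}), the two counts converge jointly to independent limits.

It follows that $\E I_A^2\to c_A^2$, so $I_A\to c_A$ in $L^2$. By (\ref{fub}) we have $(L/n^2)^dX_n\geq I_A/\omega_d$. By (\ref{mean}), $c_A/\omega_d\uparrow\gamma(f)$ as $A\to\infty$. Therefore
\begin{equation}\label{low}
\E\big(\gamma(f)-(L/n^2)^dX_n\big)^+\to0.
\end{equation}
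It remains to prove that
\begin{equation}\label{up}
\limsup_{n\to\infty}\,(L/n^2)^d\,\E X_n\leq\gamma(f).
\end{equation}
From here on, constants depend only on $d$ and $f$ unless indicated.

\medskip

\noindent{\it Step 4. Few Pareto optima are crowded.}
This step adapts the isolation arguments of Beier and V\"ocking \cite{BV2}. We gain a factor $L$ by counting all coordinates in which two close solutions differ.

Let ${\rm dist}$ be the Hamming distance and fix $\varepsilon\in(0,1)$. Call a Pareto optimal $x$ {\it crowded} if there is $x'\neq x$ with
$$|V(x')-V(x)|\leq\varepsilon r\,\min\big(1,{\rm dist}(x,x')/L\big)^2.$$
Let $X_n^\varepsilon$ be the number of Pareto optima which are not crowded. We claim that
\begin{equation}\label{crowd}
\E X_n\leq\E X_n^\varepsilon+C\varepsilon\,\E X_{n-1}.
\end{equation}

Call a pair $(x,j)$ $\eta$-{\it pivotal} if $x$ is Pareto optimal and some $x'$ with $x_j'\neq x_j$ satisfies $|V(x')-V(x)|\leq\eta$. Fix $j$ and condition on all $v_i$ with $i\neq j$. If $(x,j)$ is pivotal, the restriction $\hat x$ of $x$ to the other coordinates is Pareto optimal for these $n-1$ vectors. Given such an $\hat x$, put
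$$U=\bigcup_{\hat x'\in\{0,1\}^{n-1}}\big(V(\hat x)-V(\hat x')+[0,\infty)^D\big),\qquad u=(1-2x_j)v_j.$$
Pareto optimality of $x$ implies $u\notin U$. The existence of $x'$ implies $u+\eta\sqrt D\,\ee\in U$. Since $U$ is an increasing set, these two conditions confine $u$ to an interval of length at most $\eta\sqrt D$ on each line parallel to $\ee$. By (\ref{ass}), they hold with probability at most $C\eta$. So the expected number of $\eta$-pivotal pairs is at most $Cn\eta\,\E X_{n-1}$.

Now let $x$ be crowded because of $x'$. Choose the integer $i\geq0$ for which $\min(1,{\rm dist}(x,x')/L)$ lies in $(2^{-i-1},2^{-i}]$. Then $(x,j)$ is $\varepsilon r4^{-i}$-pivotal for at least $2^{-i-1}L$ indices $j$. The expected number of crowded $x$ is therefore at most
$$\sum_{i\geq0}\frac{Cn\varepsilon r4^{-i}}{2^{-i-1}L}\,\E X_{n-1}.$$
Since $nr=L$, this proves (\ref{crowd}).

Let $N^\varepsilon(y)$ be the number of solutions counted by $N(y)$ which are not crowded. Let $h(y)\geq1$ be the least Hamming distance between two different solutions counted by $N(y)$, with $h(y)=\infty$ if $N(y)\leq1$. The difference of two Pareto points $p,p'$ has coordinates of both signs. Hence $|\ee\cdot(p-p')|\leq\sqrt D\,|\Pi(p-p')|$, and
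\begin{equation}\label{lip}
|p-p'|\leq\sqrt{D+1}\,|\Pi(p-p')|.
\end{equation}
So the projections of the points counted by $N^\varepsilon(y)$ are at mutual distance at least $c\varepsilon r\min(1,h(y)/L)^2$. They lie in a ball of radius $r$, and thus
\begin{equation}\label{pack}
N^\varepsilon(y)\leq C\varepsilon^{-d}\max\big(1,L/h(y)\big)^{2d}\leq C\varepsilon^{-d}L^{2d}.
\end{equation}

\medskip

\noindent{\it Step 5. Close Pareto optima differ in many coordinates.}
Write $h=h(\Pi z)$. We show that for large $n$ and all $\lambda\geq1$,
\begin{equation}\label{ham}
\P(h\leq L/\lambda)\leq C\lambda^{-8d}.
\end{equation}
We need a rough bound on the depth of the front, with a good tail. The following proposition is proved in the Appendix by the second moment method of \cite{L,DF}.

\begin{pro}\label{depth}
There is $C$ such that the following holds for large $n$ and all $\delta\in[L^{-16d},1]$. With probability at least $1-C\sqrt\delta$, some $x$ satisfies
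$$|V(x)-z|\leq R:=C\delta^{-d-10}L^2/n.$$
\end{pro}

In (\ref{ham}) we may assume that $\lambda_0\leq\lambda\leq L$, where $\lambda_0$ is a large constant. Take $\delta=\lambda^{-16d}$, and suppose that the event of the proposition occurs.

Let $p$ be a Pareto point counted by $N$. Some coordinate of $p-V(x)$ is non-negative, so some coordinate of $p-z$ is at least $-R$. Since $|\Pi(p-z)|<r$, we get $\ee\cdot(p-z)\geq-\sqrt D(R+r)$, and hence $\theta\cdot(z-p)\leq CR$. In the code (\ref{code}) of $p$, this says that $s_S\leq CR$.

If $h\leq L/\lambda$, two such solutions differ on a non-empty set of at most $L/\lambda$ indices. By (\ref{lip}), their values are within $Cr$ of each other. If all these indices are at most $d$, then a non-trivial signed sum of $v_1,\ldots,v_d$ has norm at most $Cr$. This has probability $O(r)$.

Otherwise, let $T$ be the set of those indices which exceed $d$, and let $k=|T|$, so that $1\leq k\leq L/\lambda$. Then $s_T\leq CR$. Moreover, a signed sum of the $w_j$, $j\in T$, lies within $Cr$ of one of the $3^d$ combinations of $v_1,\ldots,v_d$ with coefficients in $\{-1,0,1\}$. The density of $(s_j,w_j)$ is at most $Ce^{-c|w|}$. So the probability that such a set of size $k$ exists is at most
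$$3^d\binom nk2^k\,\frac{(CR)^k}{k!}\,Cr^d\leq Cr^d\Big(\frac{C\delta^{-d-10}L^2}{k^2}\Big)^k\leq Cr^d\big(C\delta^{-d-10}\lambda^2\big)^{L/\lambda}.$$
For the last inequality we took $C\geq e^2$, so that the middle expression increases with $k\leq L$. The last factor is $\exp\big(O(L\lambda^{-1}\ln\lambda)\big)$, which is at most $\sqrt n$ if $\lambda_0$ is large. The sum over $k$ is then at most $CLr^d\sqrt n\leq CL^{-8d}\leq C\lambda^{-8d}$. This proves (\ref{ham}).

\medskip

\noindent{\it Step 6. The upper bound.}
Write $N^\varepsilon=N^\varepsilon(\Pi z)$. By (\ref{pack}) and (\ref{ham}), $\E(N^\varepsilon)^3\leq C_\varepsilon$. Since $N^\varepsilon\leq N$, H\"older's inequality gives
$$\E[\Delta N^\varepsilon]\leq\E[\Delta\min(N,A)]+A^{-1}\E[\Delta(N^\varepsilon)^2]\leq\E[\Delta\min(N,A)]+C_\varepsilon/A.$$
Let $n\to\infty$ and then $A\to\infty$. By Step 2,
$$\limsup_{n\to\infty}\E[\Delta N^\varepsilon]\leq\omega_d\,d!\,\gamma(f).$$

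The function $N^\varepsilon(y)$ vanishes outside the $r$-neighbourhood of $\Pi{\cal Z}$. The convex set $\Pi{\cal Z}$ lies in a ball of radius $\sum_j|v_j|$. So the part of the neighbourhood outside $\Pi{\cal Z}$ has volume at most $Cr(r+\sum_j|v_j|)^{d-1}$. By (\ref{pack}), its contribution to $\E\int N^\varepsilon(y)\,dy$ is $o(n^d)$. Formulas (\ref{fub}) and (\ref{facet}), applied to $N^\varepsilon$, now give
$$\limsup_{n\to\infty}\,(L/n^2)^d\,\E X_n^\varepsilon\leq\gamma(f).$$

Put $u_n=(\ln n/n^2)^d\,\E X_n$. By (\ref{crowd}),
$$u_n\leq\gamma(f)+o(1)+C\varepsilon u_{n-1}.$$
If $C\varepsilon<1$, the sequence $u_n$ is therefore bounded, and $\limsup u_n\leq\gamma(f)/(1-C\varepsilon)$. Letting $\varepsilon\to0$ proves (\ref{up}). Together with (\ref{low}), this gives convergence in $L^1$. \hfill$\Box$

\bigskip

\noindent{\bf Proof of Theorem \ref{th2}.}

\noindent{\it Step 1.} Let $f$ be uniform on $[-1,1]^D$. Then $\gamma(f)>0$. Conditionally on the last objective, we have an instance of the smoothed model with $\phi=1/2$. Hence ${\cal P}_d(n,\phi)\geq\E X_n$ for every $\phi\geq1/2$. Theorem \ref{th1} and (\ref{mo}) give the first assertion.

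\medskip

\noindent{\it Step 2.} Let $\phi\geq2$. In this step, constants depend only on $d$. Let $\beta_1,\ldots,\beta_d,\xi_1,\ldots,\xi_d$ be independent and uniform on $[-1/2,1/2]$. Let $f_\phi$ be the density of
$$v=\Big(\beta_1+\frac{\xi_1}\phi,\ \ldots,\ \beta_d+\frac{\xi_d}\phi,\ -\sum_{i=1}^d\beta_i\Big).$$
It is log-concave, since $v$ is the image of a uniform point of a cube under a surjective linear map. Take $n$ independent copies of $v$ and condition on all the $\beta$'s. The last objective becomes deterministic and linear. The other coefficients are independent and uniform on subintervals of $[-1,1]$ of length $1/\phi$. For some value of the $\beta$'s, the conditional mean of $X_n$ is at least $\E X_n$. By Theorem \ref{th1}, it suffices to show that $\gamma(f_\phi)\geq c\phi^d$.

Let $a\in\R^d$ consist of the first $d$ coordinates of $v$. Let $\zeta=\sum_i\xi_i$, which is $\phi$ times the sum of all coordinates of $v$. On $(-1/4,1/4)^{d+1}$, the joint density of $(a,\zeta)$ equals the density of $\zeta$, so it is at least $c$.

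Hence the following event has probability at least $c$: for each $j\leq d$, the pair $(a,\zeta)$ of $v_j$ lies in a small fixed neighbourhood of $(e_j/8,0)$, where $e_j$ is the $j$th basis vector of $\R^d$. On this event $\vol(v_1,\ldots,v_d)\geq c$, and $v_1,\ldots,v_d$ span a hyperplane $\{\zeta=\lambda\cdot a\}$ with all $|\lambda_i|\leq1/d$. Its normal is $\theta=\nu/|\nu|$, where
$$\nu=(1-\lambda_1/\phi,\ \ldots,\ 1-\lambda_d/\phi,\ 1)\in[1/2,3/2]^D.$$
Thus all $\theta_i\geq c$. Finally, $\theta\cdot v=(\zeta-\lambda\cdot a)/(\phi|\nu|)$, and $|\lambda\cdot a|<1/4$ for $a\in(-1/4,1/4)^d$. So $\rho(\theta)$, which is the density of $\theta\cdot v$ at $0$, is at least $c\phi$. This gives $\gamma(f_\phi)\geq c\phi^d$. \hfill$\Box$

\section{Appendix}

\noindent{\it Proof of (\ref{ball}) and (\ref{slice}).}
If $\inf_{|u-v|<\delta}f(u)<\delta$, then
$$f(v)\leq\min(f(v),\delta)+\osc_\delta f(v)\leq\sqrt{\delta f(v)}+\osc_\delta f(v).$$
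Integrating over such $v$ and using (\ref{ass}) gives (\ref{ball}).

For a non-negative function $g$, the integral of $\int_{\theta^\perp}g$ over all unit vectors $\theta$ is a constant times $\int g(v)|v|^{-1}dv$. Take $g=\osc_\delta f$, which is bounded, and split the last integral at $|v|=\sqrt\delta$. By (\ref{ass}), it is at most $C\sqrt\delta$. Hence
$$\sum_{i\geq0}2^{i/4}\int_{\theta^\perp}\osc_{2^{-i}}f<\infty$$
for almost every unit vector $\theta$. The law of $\theta$ is absolutely continuous and $\osc_\delta f$ increases with $\delta$, so (\ref{slice}) follows.

\medskip

\noindent{\it Proof of (\ref{llt}).}
Let $\chi_n$ be the characteristic function of $m-t_S$ under $\mu$. By (\ref{lln}), $\sum_jp_jt_j^3=O(L)$. Lyapunov's theorem then gives $\chi_n(\omega/\sqrt L)\to e^{-\sigma^2\omega^2/2}$.

For fixed $A\geq1$ and large $n$, at least $c_AL$ of the $t_j$ lie in $[1/(2A),1/A]$. Therefore, for $|\omega|\leq A$,
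$$|\chi_n(\omega)|\leq\exp\Big(-\sum_jp_j(1-p_j)(1-\cos\omega t_j)\Big)\leq e^{-c_A'L\omega^2}.$$
Let $\psi$ be a continuous integrable function with compactly supported Fourier transform. Fourier inversion and dominated convergence give
$$\sqrt L\int\psi(m-t_S)\,d\mu\to\frac1{\sigma\sqrt{2\pi}}\int\psi,\qquad\sup_u\Big|\int\psi(u-t_S)\,d\mu\Big|\leq\frac{C_\psi}{\sqrt L}.$$
Convergence for this class of functions implies vague convergence \cite[Chapter 10]{B}, which is the first part of (\ref{llt}). For the second part, choose $\psi\geq{\bf 1}_{[-1,1]}$.

\medskip

\noindent{\it Proof of Proposition \ref{depth}.}
By (\ref{ball}) and (\ref{ass}), outside an event of probability $C\sqrt\delta$ we have $|v_j|\leq1/\delta$ for $j\leq d$, and $f\geq\delta$ on the open balls of radius $\delta$ around $\pm v_1$. Condition on such $v_1,\ldots,v_d$ and on $\alpha$. Put
$$\delta'=\frac\delta{2D},\qquad M=\lceil2dL\delta^{-4}\rceil,\qquad J=\lceil1/\delta\rceil.$$
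Define $s_0$ by $(n-d)\,\delta s_0(2\delta')^d=2MJ$. Then $s_0\leq C\delta^{-d-6}L/n$, which is less than $\delta'$ for large $n$.

Identify $\theta^\perp$ isometrically with $\R^d$, and let
$$Q_\pm=\{(s,w):\ 0<s<s_0,\ w\in\pm v_1+[-\delta',\delta']^d\}.$$
The density of $(s_j,w_j)$ is at least $\delta{\bf 1}_{Q_+}+\delta{\bf 1}_{Q_-}$. So we can mark each index $j>d$ independently with $+$, with $-$, or not at all, in such a way that each sign has probability $\delta s_0(2\delta')^d$, and an index marked $\pm$ has $(s_j,w_j)$ uniform on $Q_\pm$.

With probability at least $1-2e^{-MJ/4}\geq1-C\delta$, each sign occurs at least $MJ$ times. Given the marks, form $J$ groups of $M$ disjoint pairs, each pair having one index of each sign. The sum of the two $w_j$ in a pair is $\delta'\xi$, where $\xi$ is the sum of two independent uniform points of $[-1,1]^d$. These vectors $\xi$ are independent, and their law depends only on $d$.

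Consider one group $\xi_1,\ldots,\xi_M$. Let $Y$ be the number of sets $T\subset\{1,\ldots,M\}$ with
$$|T|\geq M/2,\qquad|\xi_T-\tau_\emptyset/\delta'|\leq1/n.$$
For large $n$ we have $|\tau_\emptyset/\delta'|\leq2dD\delta^{-2}\leq\sqrt M$. The local limit theorem gives
$$\E Y\geq cy_0,\qquad y_0:=2^MM^{-d/2}n^{-d}\geq1.$$
A pair $T,T'$ with $|T\setminus T'|\geq M/8$ and $|T'\setminus T|\geq M/8$ contributes at most $CM^{-d}n^{-2d}$ to $\E Y^2$. There are at most $C4^Me^{-cM}$ other pairs with $T\neq T'$. They have rank two, so each contributes at most $Cn^{-2d}$ by Lemma \ref{rank}(a). Hence $\E Y^2\leq\E Y+Cy_0^2$, and
$$\P(Y>0)\geq\frac{(\E Y)^2}{\E Y^2}\geq c.$$

The groups are independent, so all of them fail with probability at most $(1-c)^J\leq C\delta$. If one succeeds with a set $T$, let $S$ be the union of the pairs in $T$, and let $B=\emptyset$. By (\ref{code}), the corresponding $x$ satisfies
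$$|V(x)-z|\leq\frac1n+2Ms_0\leq C\delta^{-d-10}\frac{L^2}n.$$
\hfill$\Box$

\medskip

\noindent{\it The examples.}
A log-concave density satisfies the first bound in (\ref{ass}). Its level sets $\{f>t\}$ are therefore convex sets of diameter at most $C(1+|\ln t|)$. The integral of $\osc_\delta f$ is at most the integral, over $0<t<\sup f$, of the volume of the $\delta$-neighbourhood of the boundary of $\{f>t\}$. This is $O(\delta)$, so (\ref{ass}) holds.

For the standard Gaussian density, $\rho=(2\pi)^{-1/2}$. The vector $\theta$ is uniform on a hemisphere and independent of the volume, and
$$\E\vol(v_1,\ldots,v_d)=2^{d/2}\,\Gamma\Big(\frac d2+1\Big),\qquad\E[\theta_1^+\cdots\theta_D^+]=\frac{\Gamma(\frac{d+1}2)}{2^d\,d!\,\pi^{(d+1)/2}}.$$
By the duplication formula for Euler's Gamma function, the product of these two numbers is $2^{-d}(2\pi)^{-d/2}$. This gives $\gamma(f)=\frac1{d!}\big(\frac\pi{12d}\big)^d$.

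For the knapsack problem, $d=1$ and $v_1=(p,-w)$, with $p$ and $w$ independent and uniform on $[0,1]$. Then $\theta=(w,p)/|v_1|$ and $\rho(\theta)=|v_1|/\max(p,w)$. Hence
$$\gamma(f)=\frac{\pi^2}3\,\E\min(p,w)=\frac{\pi^2}9.$$

\end{document}
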